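# Edge fluctuations of sample covariance matrices with arbitrarily dependent coordinates, with applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the extreme eigenvalues of a sample covariance matrix formed from $n$ independent copies of a vector $x\in\mathbb R^p$, where $p\asymp n$. We do not assume independent coordinates, an elliptical form, or concentration of quadratic forms. We assume that $|x|=O(\sqrt n)$, that the marginals of $x$ have bounded moments and are nondegenerate, and that the edge is regular. We prove that
$$\lambda_1=\Lambda+\frac1n\sum_{i=1}^n\big(h(x_i)-\mathbb Eh\big)+a^{1/3}n^{-2/3}\,\mathsf T^{(n)},$$
where $\mathsf T^{(n)}$ is asymptotically Tracy–Widom and asymptotically independent of the sum. The numbers $\Lambda,a$ and the influence function $h$ are determined by two matrix equations. Thus the limit is Gaussian when $\operatorname{Var}h\gg n^{-1/3}$, Tracy–Widom when $\operatorname{Var}h\ll n^{-1/3}$, and a convolution of the two in between. The gaps between the leading eigenvalues have the GOE law in all three regimes. As applications, we obtain universal critical values for spike detection and a consistent data-driven approximation of the law of $\lambda_1-\Lambda$.

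## 1. Introduction

The leading eigenvalues of a sample covariance matrix are the basic statistics of principal component analysis, factor analysis and signal detection. When the dimension is comparable to the sample size, they are usually calibrated by the Tracy–Widom (TW) law. Ding, Xie, Yu and Zhou [12] showed that one random scale factor can invalidate this calibration. They treated $x=\xi\Sigma^{1/2}\theta$, with $\theta$ spherical or with independent entries. At a square-root edge they found a TW term plus a Gaussian term generated by the radii $\xi_i$.

A scale factor is only one source of dependence between coordinates. Class labels, latent states and products of features are others. We determine the edge law without specifying the source. Consider
$$H=A+\frac1n\sum_{i=1}^n\chi_i\,x_ix_i^{\mathsf T},\tag{1.1}$$
where $A$ is deterministic and symmetric, and the $(x_i,\chi_i)$ are i.i.d. copies of $(x,\chi)\in\mathbb R^p\times\{\pm1\}$. The choice $A=0,\chi=1$ gives the sample covariance matrix, and $\chi=-1$ gives access to its smallest eigenvalues. Real weights, which may depend on $x$, can be absorbed into $(x,\chi)$.

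### 1.1 Earlier work

For vectors that are linear images of independent coordinates, TW limits are classical [16, 17, 20, 24]. Later work replaced independence by *concentration of quadratic forms*:
$$x^{\mathsf T}Bx-\mathbb E\,x^{\mathsf T}Bx=O_\prec(\|B\|_F)\qquad\text{for every deterministic }B.\tag{1.2}$$
Local laws under (1.2) are proved in [14, 22]. Bao and Xu [3] obtained the TW law for unconditional log-concave vectors. Chen and Lyu [9] recently obtained it under (1.2) and edge regularity alone.

Condition (1.2) fails for scale mixtures, for mixtures of well separated covariance classes, and for tensor products. The fluctuation results that allow it to fail rely on a separable or elliptical structure [11, 12, 18, 29]. For general laws with assumptions on marginals, bounds up to constants are known [26]. First-order limits are known under an additional tail condition on all projections [7]; see also [25].

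The usual bootstrap fails for eigenvalues in this regime [13]. A corrected multiplier bootstrap for the edge is developed in [10].

### 1.2 Overview of the results and methods

Theorem 3.1 gives the joint law of the leading eigenvalues with no structural assumption on $x$. To our knowledge it is the first such result that needs neither (1.2) nor a separable or elliptical form. It shows that the transition at $n^{-1/3}$ found in [12] is a general phenomenon, and that the Gaussian term is always a sample mean. A term of this kind also occurs for sparse random graphs [15].

We use several known ideas:

- rank-one barrier updates [4, 7, 25];
- the replacement of a deterministic "free" part of a matrix by its summands, one at a time [28];
- characteristic flows [27], with a moving barrier as in [1];
- the flatness condition of [2];
- a normal approximation argument in the style of [8];
- column-by-column comparison [3, 24], followed by the theorem of Landon and Yau [19].

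The two new ingredients are a martingale for the predicted edge and a two-replica argument for its eigenvectors. They are described in Section 3.2.

Section 2 sets up the model, Section 3 states the results, and Section 4 gives the applications. The proofs are in Appendices A–E.

**Conventions.** Eigenvalues are listed in decreasing order. We write $\preceq$ for the semidefinite order and $B>0$ for positive definiteness. The notation $B\asymp tI$ means $ctI\preceq B\preceq CtI$. Matrix errors $O(\cdot)$ refer to the operator norm. We write $X=O_\prec(t)$ if $\mathbb P(|X|>n^\epsilon t)=O(n^{-D})$ for all $\epsilon,D>0$. Constants may depend on the fixed parameters, but constants in exponents are absolute.

## 2. The model and its spectral edge

### 2.1 Basic assumptions

**Assumption 2.1.** There are constants $K,K_q$ such that:

1. $K^{-1}\le p/n\le K$, $\|A\|\le K$, and $|x|^2\le Kn$ almost surely.
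2. $\|\langle x,u\rangle\|_{L^q}\le K_q$ for every $q$ and every unit vector $u$.
3. (Flatness.) $\mathbb E\langle x,u\rangle^2\langle x,v\rangle^2\ge K^{-1}$ for all unit vectors $u,v$.

Flatness follows from the small-ball bound $\sup_u\mathbb P(|\langle x,u\rangle|\le c)\le1/3$. Unbounded laws are covered by first conditioning each sample on an event of probability $1-o(1/n)$.

### 2.2 The edge equations and examples

Put $y=x/\sqrt n$. For a matrix $M$, define
$$w=\frac1{1-\chi y^{\mathsf T}My},\qquad R(M)=\mathbb E[\chi w\,xx^{\mathsf T}],\qquad \mathcal S(B)=\mathbb E[w^2(y^{\mathsf T}By)\,xx^{\mathsf T}].\tag{2.1}$$
The map $\mathcal S$ is the derivative of $R$ at $M$.

**Definition 2.2.** The *edge equations* for $(\Lambda,M,W)$ are
$$A+M^{-1}+R(M)=\Lambda I,\qquad W=M\mathcal S(W)M,\qquad\operatorname{tr}W=n.\tag{2.2}$$

These are the first-order conditions for minimizing $\lambda_1(A+M^{-1}+R(M))$ over $M>0$, a formula of Lehner's type [21].

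**Assumption 2.3 (regular edge).** The system (2.2) has a solution with $K^{-1}I\preceq M,W\preceq KI$ and $\chi y^{\mathsf T}My\le1-K^{-1}$ almost surely.

The bound on $M$ excludes outliers created by the population. The bound on $y^{\mathsf T}My$ excludes outliers created by single samples. They correspond to the two conditions behind the square-root regime of [12].

Define
$$h=\chi w\,y^{\mathsf T}Wy,\qquad\vartheta=\operatorname{Var}h,\qquad a=\frac1n\operatorname{tr}(WM^{-1})^3+\mathbb Eh^3.\tag{2.3}$$
We also write $b=\mathbb Eh^2$ and $\langle B\rangle=n^{-1}\operatorname{tr}WB$. The function $h$ is bounded, and $b\asymp1$. To verify regularity it suffices to solve (2.2) approximately.

**Lemma 2.4.** *Suppose Assumption 2.1 holds. Let $(\Lambda,M,W)$ satisfy the bounds of Assumption 2.3 and $\operatorname{tr}W=n$, and solve the two matrix equations up to errors of norm $\delta$. If $\delta$ is below a constant, there is an exact regular solution within $O(\delta)$, and $a\asymp1$. Moreover, if $\delta=0$ and $A$ is replaced by $A+B$ with $\|B\|$ small, then $\Lambda$ changes by $\langle B\rangle+O(\|B\|^2)$.*

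In both examples below, $A=0$ and $\chi=1$.

**Example 2.5.** Suppose $\mathbb E[xx^{\mathsf T}\mid|x|]$ is a multiple of $I$. Put $\phi=p/n$ and $\xi^2=|x|^2/n$. Then $M=\mathsf gI$ and $W=\phi^{-1}I$, where $\mathsf g$ is the critical point of
$$\mathsf g\longmapsto\mathsf g^{-1}+\phi^{-1}\,\mathbb E\frac{\xi^2}{1-\mathsf g\xi^2}.$$
The critical value is $\Lambda$, and $h=\phi^{-1}\xi^2/(1-\mathsf g\xi^2)$. The edge is regular if $\mathsf g\xi^2\le1-c$. If $|x|^2=p$, then $\Lambda=(1+\sqrt\phi)^2$, $a=(1+\sqrt\phi)^4/\sqrt\phi$ and $\vartheta=0$.

**Example 2.6.** In the model $x=\xi\Sigma^{1/2}\theta$ of [12], normalized so that $\theta$ is isotropic, the scalar edge equations give an approximate solution after truncation. It is $M=(\Lambda-m_2\Sigma)^{-1}$ and $W\propto\Sigma M^2$, where $m_1=n^{-1}\operatorname{tr}\Sigma M$ and $m_2=\mathbb E[\xi^2/(1-m_1\xi^2)]$. Hence
$$h=\frac{\operatorname{tr}\Sigma^2M^2}{\operatorname{tr}\Sigma M^2}\cdot\frac{\xi^2}{1-m_1\xi^2}+o(1).$$
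The first factor is forced by homogeneity in $\Sigma$. It is absent from the variance formula in the 2023 preprint [12].

## 3. Main results and proof strategies

### 3.1 Main results

Let $(\mathsf T_j)_{j\ge1}$ be the limit of $(N^{2/3}(\mu_j-2))_{j\ge1}$, where the $\mu_j$ are the eigenvalues of an $N\times N$ GOE matrix. Thus $\mathsf T_1$ has the real TW law. Write $\lambda_j=\lambda_j(H)$ and $h_i=h(x_i,\chi_i)$, and put
$$L_k=\frac1n\sum_{i\le k}(h_i-\mathbb Eh).$$

**Theorem 3.1.** *Suppose Assumptions 2.1 and 2.3 hold, and fix $m\in\mathbb N$.*

1. *For $j\le m$, we have $\lambda_j=\Lambda+L_n+O_\prec(n^{-2/3})$.*
2. *We have*
$$\Big(a^{-1/3}n^{2/3}(\lambda_j-\Lambda-L_n)\Big)_{j\le m}\Longrightarrow(\mathsf T_j)_{j\le m}.$$
*The left side is asymptotically independent of $\sqrt{n/\vartheta}\,L_n$, which is read as $0$ if $\vartheta=0$.*

**Corollary 3.2.** *Let $Z$ be standard Gaussian and independent of $\mathsf T_1$. Then*
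$$\sup_t\Big|\mathbb P(\lambda_1-\Lambda\le t)-\mathbb P\Big(\sqrt{\vartheta/n}\,Z+a^{1/3}n^{-2/3}\mathsf T_1\le t\Big)\Big|\longrightarrow0.$$

**Remark 3.3 (tensor data).** Let $x$ be the tensor product of $\nu$ independent standard Gaussian vectors in $\mathbb R^{d_0}$, with $\nu$ fixed and $p=d_0^{\,\nu}$. Condition each factor to have squared norm $d_0(1+O(d_0^{-1/3}))$. Hypercontractivity and the small-ball inequality of [6] give Assumption 2.1. Example 2.5 applies, with $\vartheta\sim2\nu(1+\sqrt\phi)^4/d_0$. So the limit of $\lambda_1$ is TW for $\nu\le2$, a nontrivial convolution for $\nu=3$, and Gaussian for $\nu\ge4$.

**Remark 3.4 (scope).** Flatness cannot simply be dropped. Let $x$ be uniform on the sphere of radius $\sqrt p$ in one of two orthogonal halves of $\mathbb R^p$, chosen by a fair coin. All other assumptions hold and $\vartheta=0$. Yet $\lambda_1$ fluctuates on the scale $n^{-1/2}$, because the two class sizes do.

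Our form of flatness excludes some laws covered by [9], such as independent signs. We also do not treat irregular edges, where [12] finds Weibull, Gumbel and Fréchet limits.

### 3.2 Strategy of the proof

Without (1.2), the quadratic form $y^{\mathsf T}Gy$ of a resolvent $G$ is not close to a number. We compare it with the random variable $y^{\mathsf T}My$ instead.

We reveal the samples one at a time and replace those not yet revealed by their deterministic effect. The resulting predictions of the resolvent and of the edge are martingales, up to summable drifts. Each sample moves the predicted edge by about $(h_i-\mathbb Eh)/n$. This proves part 1 (Appendix B).

The last $n^{2/3+\epsilon_1}$ samples create the TW fluctuation. To see this, we need the weighted fourth moments of $x$ along the edge eigenvectors to have Gaussian form. We show that the discrepancy is small in a Hilbert–Schmidt norm weighted by an earlier resolvent. We then bound the dual norm using two conditionally independent copies of the eigenvectors (Appendix C).

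Finally, we replace the last samples by Gaussian ones and apply [19] (Appendix D).

## 4. Statistical applications

### 4.1 Detection of spikes

The shift $L_n$ is common to all leading eigenvalues, so it cancels in Onatski's statistic [23]
$$\mathbb T(H)=\max_{j\le m}\frac{\lambda_j-\lambda_{j+1}}{\lambda_{j+1}-\lambda_{j+2}}.$$

**Corollary 4.1.** *Under the assumptions of Theorem 3.1, $\mathbb T(H)$ converges in law to the same function of $(\mathsf T_j)$. Suppose $H'\succeq H$, $\operatorname{rank}(H'-H)\le m$, and $n^{2/3}(\lambda_1(H')-\lambda_1)\to\infty$ in probability. Then $\mathbb T(H')\to\infty$ in probability.*

Thus the GOE critical values remain valid even when $\lambda_1$ itself is Gaussian.

### 4.2 Estimating the law of the largest eigenvalue

Put $\eta=n^{-2/5}$ and $\widehat G=(\lambda_1+\eta-H)^{-1}$. Define
$$\hat h_i=\frac{n}{\operatorname{tr}\widehat G^2}\cdot\frac{\chi_i\,y_i^{\mathsf T}\widehat G^2y_i}{1+\chi_i\,y_i^{\mathsf T}\widehat Gy_i},\qquad\hat a=\frac{n^2}{4\eta\,(\operatorname{tr}\widehat G^2)^2}.$$
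Let $\hat\vartheta$ be the empirical variance of the $\hat h_i$.

**Theorem 4.2.** *Under the assumptions of Theorem 3.1, we have $\max_i|\hat h_i-h_i|=O_\prec(n^{-1/5})$, and $\hat a/a\to1$ in probability. Given the data, the law of*
$$\sqrt{\hat\vartheta/n}\,Z+\hat a^{1/3}n^{-2/3}\mathsf T_1$$
*approximates the law of $\lambda_1-\Lambda$. The Kolmogorov distance between them tends to zero in probability.*

This gives asymptotically exact confidence intervals for $\Lambda$, without a model for $x$ and without knowing the regime.

## Appendix A. Preliminary results

Fix a large integer $q$. For a complex matrix $B$, let $\|B\|_*$ be $1/n$ times the sum of its singular values. Let $[B]=\|y^{\mathsf T}By\|_{L^q}$, where the norm is taken over an independent sample. Assumption 2.1, the singular value decomposition and Hölder's inequality give
$$[B]+\frac{|\operatorname{tr}B|}n\le C\|B\|_*,\qquad\big\||By|^2\big\|_{L^q}\le\frac{C\|B\|_F^2}n,\qquad\big\|\mathbb E[f\,xx^{\mathsf T}]\big\|\le C\|f\|_{L^2}.\tag{A.1}$$
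Since $w\asymp1$, flatness gives
$$\mathcal S(B)\asymp(n^{-1}\operatorname{tr}B)\,I\qquad\text{for }B\succeq0.\tag{A.2}$$
Pairs $(X,\zeta)$ of a symmetric matrix and a scalar are normed by $\|X\|+|\zeta|$.

**Lemma A.1.** *Let $G>0$ and $0\le\tau\le\ell$. Suppose $J\asymp\ell I$ satisfies*
$$\operatorname{tr}GJG=n,\qquad\tau\mathcal S(GJG)\preceq J-c(\ell-\tau)I+\delta\ell I.$$
*Put $\varphi(X)=\frac\ell n\operatorname{tr}GXG$. If $\delta$ is small enough, the map $(X,\zeta)\mapsto(X+\zeta I-\tau\mathcal S(GXG),\,\varphi(X))$ has a bounded inverse.*

*Proof.* It suffices to treat real pairs. The functional $\varphi$ is positive, with $\varphi(J)=\ell$ and $\varphi(I)\asymp1$. By (A.2), for some $c_1>0$ the map
$$\mathcal TX=\tau\mathcal S(GXG)-c_1\frac\tau\ell\varphi(X)I$$
preserves order. It satisfies $\mathcal TJ\preceq(1-c_2)J$, so $\|\mathcal T^j\|\le C(1-c_2)^j$. Hence $(1-\mathcal T)^{-1}$ is bounded, and $(1-\mathcal T)^{-1}I\succeq I$.

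The image of $(X,\zeta)$ is $(Y,t)$ exactly when
$$X=(1-\mathcal T)^{-1}\big(Y-(\zeta-c_1\tau t/\ell)I\big),\qquad\varphi(X)=t.$$
The second equation determines $\zeta$, with the required bound. ∎

*Proof of Lemma 2.4.* Consider the system
$$A+G^{-1}+R(G)=zI,\qquad\operatorname{tr}G=\operatorname{tr}M+ns.\tag{A.3}$$
Write $G=(M^{-1}-X)^{-1}$ and $z=\Lambda+\zeta$. The linearization at zero is the map of Lemma A.1, with $G=M$, $\tau=\ell=1$ and $J=M^{-1}WM^{-1}$. The inverse function theorem gives a bounded holomorphic solution $(G_0(s),z_0(s))$ for $|s|\le c$. Writing a dot for $d/ds$, at $s=0$ we have
$$(G_0,\dot G_0,z_0,\dot z_0)=(M,W,\Lambda,0)+O(\delta).$$

Differentiate (A.3) twice and pair with $W$. The terms containing $\ddot G_0$ cancel up to $O(\delta)$, so $\ddot z_0(0)=2a+O(\delta)$. Next use $M^{-1}WM^{-1}=\mathcal S(W)+O(\delta)$ and the Cauchy–Schwarz inequality:
$$\frac1n\operatorname{tr}(WM^{-1})^3=\mathbb E\big[w^2(y^{\mathsf T}Wy)(y^{\mathsf T}WM^{-1}Wy)\big]+O(\delta)\ge\mathbb E\frac{w^2(y^{\mathsf T}Wy)^3}{y^{\mathsf T}My}-O(\delta).$$
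Since $(y^{\mathsf T}My)^{-1}+\chi w=w/y^{\mathsf T}My$, we get $a\ge c\,\mathbb E|y|^4-O(\delta)\ge c'$.

Thus $\dot z_0$ vanishes at some real $s=O(\delta)$. At that point $(z_0,G_0,\dot G_0)$ solves (2.2).

For the last assertion, subtract the first equations of the two exact solutions and pair with $W$. The term linear in the change of $M$ vanishes by (2.2). ∎

For an exact solution, we have shown that
$$G_0(s)=M+sW+O(s^2),\qquad z_0(s)=\Lambda+as^2+O(|s|^3).\tag{A.4}$$

**Lemma A.2.** *Let $B,Y$ be complex symmetric, with $B$ invertible and $\|Y\|\le Cn^{\epsilon-1}$. Write $\|QB\|_y=\|QB\|_F+\sqrt n\,|QBy|$. Suppose that $\|B\|_y\le n^{1-2\epsilon}$ and that $\omega=\chi/(1-\chi y^{\mathsf T}By)$ is bounded. Let $B^+=(B^{-1}+Y-\chi yy^{\mathsf T})^{-1}$. Then for all $Q,Q'$ with $p$ columns,*
$$Q(B^+-B)Q'^{\mathsf T}=QB(\omega yy^{\mathsf T}-Y)BQ'^{\mathsf T}+\mathcal E,$$
*where the singular values of $\mathcal E$ sum to at most $Cn^{2\epsilon-2}\|QB\|_y\|Q'B\|_y\|B\|_y$.*

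*Proof.* Put $\tilde B=B+\omega Byy^{\mathsf T}B$, so that $B^+-\tilde B=-\tilde BYB^+$. Both $\|Q(\tilde B-B)\|_F$ and $\|Q(B^+-B)\|_F$ are at most $Cn^{\epsilon-1}\|QB\|_y\|B\|_y$. Now replace $\tilde B$ and $B^+$ by $B$ in $Q\tilde BYB^+Q'^{\mathsf T}$. ∎

## Appendix B. The martingale for the edge

Fix $0<\epsilon\le1/100$, and put $\kappa=n^{-2\epsilon}$ and $\varrho=n^{-1/3+9\epsilon}$. Call an event *likely* if it fails with probability $O(n^{-D})$, where $D$ can be made as large as needed by increasing $q$.

To avoid poles, we replace $R$ by a Taylor polynomial. With $r=\lceil4/\epsilon\rceil$, set
$$f_B=\sum_{j=0}^r(\chi w)^{j+1}\big(y^{\mathsf T}(B-M)y\big)^j,\qquad\mathcal R(B)=\mathbb E[f_B\,xx^{\mathsf T}].$$
Then $\mathcal R(M)=R(M)$ and $\mathcal R'(M)=\mathcal S$. The derivative $\mathcal R'(B)$ is symmetric for the bilinear trace pairing. If $[B-M],[B'-M]\le1$, then (A.1) gives
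$$\|\mathcal R(B)\|\le C,\qquad\|\mathcal R'(B)X\|\le C[X],\qquad\|(\mathcal R'(B)-\mathcal R'(B'))X\|\le C[B-B'][X].\tag{B.1}$$
From now on $(G_0,z_0)$ solves (A.3) with $\mathcal R$ in place of $R$. The expansion (A.4) is unchanged.

Let $H_k=A+\sum_{i\le k}\chi_iy_iy_i^{\mathsf T}$ and $\tau_k=1-k/n$. Let $\mathbb E_k$ denote conditional expectation given the first $k$ samples. We solve
$$H_k+G^{-1}+\tau_k\mathcal R(G)=zI,\qquad\operatorname{tr}G=\operatorname{tr}M+ns\tag{B.2}$$
for $s\in I_k=[-\kappa,s_k^+]$, where $s_k^+=\kappa\tau_k-\varrho$. The control parameters at $(k,s)$ are
$$\ell=\tau_k+|s|,\qquad d=s_k^+-s+(n\ell)^{-1/2},\qquad g=\frac1{\ell d},\qquad\Theta=\frac{n^{4\epsilon}}{\ell\sqrt{nd}}.$$
They satisfy $\ell\ge\varrho$, $d\le\min(\ell,2\kappa)$, $g\le\sqrt{n/\ell}$ and $\Theta\le\kappa$.

**Proposition B.1.** *The following are likely. For each $0\le k\le n$, the system (B.2) has an analytic solution $(G_k,z_k)$ on $I_k$, with $G_k>0$ and*
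$$\ell^{-1}[G_k-G_0]+[\dot G_k-\dot G_0]+\ell^{-1}|\dot z_k-\dot z_0|\le\Theta.\tag{B.3}$$
*If $\kappa\tau_k\ge2\varrho$, this bound extends to complex $|s|\le c\,d_k(0)$, with $\ell,\Theta$ evaluated at $s=0$.*

*If $s\in\{0,-2\varrho\}$ and $\kappa\tau_k+|s|\ge2\varrho$, then*
$$|z_k(s)-z_0(s)-L_k|\le n^{7\epsilon}\Big(\frac1{n\ell}+\frac{|s|}{\sqrt n}\Big).\tag{B.4}$$

*Proof.* We use induction on $k$. The case $k=0$ is (A.4).

**Step 1: consequences of (B.3).** By (A.4), we have $[G_k-M]+[\dot G_k-W]\le C\kappa$ and $\dot z_k=-2a(\ell-\tau_k)+O(\kappa\ell)$. Differentiating (B.2), and using (B.1) and (A.2), gives
$$J:=-\frac d{ds}G_k^{-1}=\tau_k\mathcal R'(G_k)\dot G_k-\dot z_kI\asymp\ell I,\qquad\dot G_k=G_kJG_k.\tag{B.5}$$
Since $\operatorname{tr}\dot G_k=n$, it follows that $\|G_k\|_F^2\asymp n/\ell$.

Integrate $J$ from $s$ to $s_k^+$ and use $G_k(s_k^+)>0$. This gives $G_k^{-1}\succeq c\ell(s_k^+-s)I$. Together with the Frobenius bound, we obtain $\|G_k\|\le Cg$.

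Define
$$\mathcal L_{B,t}(X,\zeta)=\Big(X+\zeta I-t\,\mathcal R'(B)(BXB),\ \frac\ell n\operatorname{tr}BXB\Big).$$
Lemma A.1 applies with $\delta=C\kappa$. By (B.1), its map differs from $\mathcal L_{G_k,\tau_k}$ by $O(\kappa)$. So $\mathcal L_{G_k,\tau_k}$ has a bounded inverse.

**Step 2: adding one sample.** Let $\Gamma=n^{-2}\mathbb Z\cup\{-2\varrho\}$. Call the next sample $(y,\chi)$ *good* if
$$|G_k(s)y|^2\le n^\epsilon/\ell,\qquad|y^{\mathsf T}(G_k(s)-M)y|\le n^{-\epsilon}\qquad\text{for all }s\in\Gamma\cap I_k.$$
By Markov's inequality, this fails with conditional probability $O(n^{2-q\epsilon})$.

Fix $s_0\in\Gamma\cap I_k$, evaluate $\ell,d,g$ there, and write $G_\circ=G_k(s_0)$. For complex symmetric $X$ with $\|X\|\le c_0/g$, put $B=(G_\circ^{-1}-X)^{-1}$. For a good sample, the Neumann series gives
$$\|B\|\le Cg,\qquad\|B\|_F^2\le\frac{Cn}\ell,\qquad\|B-G_\circ\|_*\le\frac{C\|X\|}\ell,\qquad|By|^2\le\frac{Cn^\epsilon}\ell,$$
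and $|y^{\mathsf T}(B-M)y|\le Cn^{-\epsilon}$. Hence $\omega=\chi/(1-\chi y^{\mathsf T}By)$ is bounded. The matrix
$$B^+=(B^{-1}-\chi yy^{\mathsf T})^{-1}=B+\omega Byy^{\mathsf T}B$$
satisfies $\|B^+\|\le Cg$ and $\|B^+-B\|_*\le Cn^{\epsilon-1}/\ell$.

Define
$$\Psi(X,\zeta)=\Big(X+\zeta I-\tau_k\mathcal R(B)+\tau_k\mathcal R(G_\circ),\ \frac\ell n\operatorname{tr}(B-G_\circ)\Big).$$
Define $\Psi^+$ in the same way, with $\tau_{k+1}\mathcal R(B^+)$ in place of $\tau_k\mathcal R(B)$ and with $B^+$ in the trace. At step $k$, the system (B.2) for $(B,z_k(s_0)+\zeta)$ reads $\Psi=(0,\ell(s-s_0))$. At step $k+1$, the system for $(B^+,z_k(s_0)+\zeta)$ reads $\Psi^+=(0,\ell(s-s_0))$.

The differentials of $\Psi$ and $\Psi^+$ are $\mathcal L_{B,\tau_k}$ and $\mathcal L_{B^+,\tau_{k+1}}$. For the matrices at hand, (B.1) gives
$$\|\mathcal L_{B',t'}-\mathcal L_{B,t}\|\le C\ell g\,\|B'-B\|_*+Cg|t'-t|.$$
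Also $\|\Psi^+-\Psi\|\le Cn^{\epsilon-1}\ll1/g$.

Take $c_0$ small. By the contraction principle, for complex $|s-s_0|\le c_1d$ each system has a unique solution with $\|X\|+|\zeta|\le c_0/g$. Both solutions are holomorphic in $s$. Their difference $(\delta X,\Delta z)$ is $O(n^{\epsilon-1})$. By uniqueness, the new solutions patch together over $I_{k+1}$ and are real there. They are positive definite, since $\chi y^{\mathsf T}By<1$.

Fix $s$ in this disc and write
$$G=G_k(s),\qquad N=\omega yy^{\mathsf T}-\mathcal R(G)/n,\qquad\mathsf e=g\,n^{2\epsilon-2}.$$
Expanding $\Psi^+$ about the old solution gives
$$\mathcal L_{G,\tau_k}\big(\delta X+\mathcal R(G)/n,\ \Delta z\big)=\Big(\tau_k\mathcal R'(G)(GNG),\ -\frac\ell n\operatorname{tr}GNG\Big)+O(\mathsf e).$$
Let $(\tilde X,\tilde\zeta)$ solve this linear system without the error term. That is,
$$\tilde X+\tilde\zeta I=\tau_k\mathcal R'(G)\big(G(N+\tilde X)G\big),\qquad\operatorname{tr}G(N+\tilde X)G=0.\tag{B.6}$$
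Write $\Delta G=G_{k+1}(s)-G$. The resolvent identity yields
$$\Delta z=\tilde\zeta+O(\mathsf e),\qquad\omega yy^{\mathsf T}+\delta X=N+\tilde X+O(\mathsf e),\qquad\|\Delta G-G(N+\tilde X)G\|_*\le C\mathsf e/\ell.\tag{B.7}$$

The main terms are linear in $N$. On good samples $\omega=f_G+O(n^{-4})$, so $\|\mathbb E_k[N\mathbf 1_{\rm good}]\|\le n^{-3}$. Set the increments to zero once a sample is bad or (B.3) has failed. Then throughout the disc,
$$|\Delta z|+\ell\|\Delta G\|_*\le Cn^{\epsilon-1},\qquad|\mathbb E_k\Delta z|+\ell\|\mathbb E_k\Delta G\|_*\le C\mathsf e.\tag{B.8}$$
By Cauchy's formula, the $s$-derivatives obey the same bounds on the half disc, with an extra factor $C/d$.

**Step 3: summation.** Fix $k$ and $s\in\Gamma\cap I_k$. Subscripts on the control parameters indicate the step. Put $\alpha_j=n^{\epsilon-1}/(\ell_kd_j)$ for $j<k$. By (B.8), the $j$th increment of $(\ell_k^{-1}G,\dot G,\ell_k^{-1}\dot z)$ is $O(\alpha_j)$, and its conditional mean is $O(\alpha_j^2)$. Here matrices are measured in $\|\cdot\|_*$.

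Since $\kappa^2n\ell_k^3\ge1$, we have $d_j\ge c\,(d_k+\kappa(\tau_j-\tau_k))$. Therefore
$$\sum_{j<k}\alpha_j^2\le\frac{Cn^{2\epsilon}}{\kappa n\ell_k^2d_k}=Cn^{-4\epsilon}\Theta_k^2.$$
Apply Burkholder's inequality on the product of the sample space with the space of an independent test sample. The stopped left side of (B.3) then has $L^q$ norm at most $Cn^{-2\epsilon}\Theta_k$. By Markov's inequality and a union bound, it is likely to be below $\Theta_k/2$ at all grid points and all steps.

Second derivatives in $s$ are $O(n)$ by Cauchy's formula, so (B.3) follows between grid points. This closes the induction. The same estimate on a fine grid in the disc $|s|\le c\,d_k(0)$ gives the complex version.

**Step 4: identification of the shift.** Pair the first equation of (B.6) with $\dot G$. Use the symmetry of $\mathcal R'(G)$, then (B.5), then the second equation of (B.6):
$$\operatorname{tr}\dot G\tilde X+n\tilde\zeta=\operatorname{tr}\big[(J+\dot z I)G(N+\tilde X)G\big]=\operatorname{tr}\dot G(N+\tilde X).$$
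Hence $n\tilde\zeta=\operatorname{tr}\dot GN$. Up to $O(n^{-2})$, this is the conditionally centred version of $\omega\,y^{\mathsf T}\dot Gy$. On good samples, $\omega\,y^{\mathsf T}\dot Gy$ differs from $h$ by $O(|s|+\Theta_j)$ in $L^q$.

Under the hypothesis of (B.4), we have $d_j\ge\kappa\ell_j/2$ for $j\le k$. Thus $\Theta_j^2\le Cn^{10\epsilon}/(n\ell_j^3)$ and $\sum_{j<k}\mathsf e_j\le Cn^{4\epsilon}/(n\ell_k)$. Burkholder's and Markov's inequalities give (B.4). ∎

*Proof of Theorem 3.1(1).* At $k=n$ we have $G_n(s)=(z_n(s)-H)^{-1}>0$. By (B.3) and (B.5),
$$\dot z_n(s)=2as(1+o(1)),\qquad\operatorname{tr}G_n(s)^2=n/|\dot z_n(s)|.$$
Put $z'=z_n(-2\varrho)$ and $z''=z_n(-4\varrho)$. Then $\lambda_1<z'=\Lambda+L_n+O(\varrho^2)$ by (B.4). Also $0<z''-z'\le C\varrho^2$, and
$$\operatorname{tr}(z''-H)^{-2}\le0.6\operatorname{tr}(z'-H)^{-2}\asymp n/\varrho.$$
The first $m$ eigenvalues contribute only $O(\varrho^{-4})=o(n/\varrho)$ to the last trace.

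If $z'-\lambda_m\ge C'\varrho^2$ with $C'$ large, then every remaining term keeps at least $0.9$ of its value when $z'$ is replaced by $z''$. This is a contradiction. Hence $\lambda_j=\Lambda+L_n+O(\varrho^2)$ for $j\le m$, and $\epsilon$ is arbitrary. ∎

Integrating $\dot z_n$ also shows that the following is likely:
$$\frac1n\operatorname{tr}(\lambda_1+\eta-H)^{-2}=\frac{1+o(1)}{2\sqrt{a\eta}},\qquad n^{-2/3+20\epsilon}\le\eta\le n^{-5\epsilon}.\tag{B.9}$$

## Appendix C. Moments along the edge eigenvectors

Choose constants $\epsilon\ll\epsilon_1\ll\epsilon_2\ll\epsilon_3\ll1$, each small in terms of the next. Fix $k$ with $\tau:=\tau_k\sim n^{-1/3+\epsilon_1}$, and put
$$G=G_k(0),\qquad V=-G^{-1},\qquad\eta_w=n^{-2/3+\epsilon_2}.$$
Let $P$ be the spectral projection of $V$ onto $[-\eta_w,0]$, and let $P^\perp=I-P$.

By (B.5), $G_k(-\sqrt\eta)^{-1}\preceq G^{-1}+C\eta I$ for $\tau^2\le\eta\le\kappa^2$. Monotonicity of eigenvalues then gives
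$$\operatorname{tr}(V^2+\eta^2)^{-1}\le Cn\eta^{-1/2},\qquad\operatorname{rank}P\le Cn\eta_w^{3/2},\qquad\|P^\perp G\|_F^2\le Cn\eta_w^{-1/2}.\tag{C.1}$$

**Proposition C.1.** *With probability $1-o(1)$, the following hold for all $u_1,\dots,u_4$ in an orthonormal eigenbasis of $V$ on the range of $P$, each up to an error $n^{-\epsilon_3/5}$:*
$$u_1^{\mathsf T}R(M)u_2=(\mathbb Eh)\,\delta_{12},\qquad u_1^{\mathsf T}\mathcal S(W)u_2=b\,\delta_{12},$$
$$\mathbb E_x\Big[w^2\prod_{l=1}^4\langle x,u_l\rangle\Big]=b\,(\delta_{12}\delta_{34}+\delta_{13}\delta_{24}+\delta_{14}\delta_{23}).$$
*Here $\delta_{ll'}=\langle u_l,u_{l'}\rangle$.*

The proof uses two lemmas.

**Lemma C.2.** *Let $j\le j'\le k$. Let $v$ be a real vector determined by the first $j$ samples and by independent extra randomness. Put $\mathsf v_i=v^{\mathsf T}\dot G_i(0)v$. It is likely that*
$$|\mathsf v_{j'}-\mathsf v_j|\le\frac{n^{C\epsilon}\mathsf v_j}{\sqrt{n\tau_{j'}^3}},\qquad|v^{\mathsf T}(G_{j'}(0)-G_j(0))v|\le\frac{n^{C\epsilon}\mathsf v_j}{\sqrt{n\tau_{j'}}}.$$

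*Proof.* By (B.5), $|G_i(s)v|^2\le C\mathsf v_i/\tau_i$ on the disc about $0$, whose radius is of order $\kappa\tau_i$. Apply Lemma A.2 with $Q=Q'=v^{\mathsf T}$ and $Y=-\delta X$, and then (B.7). Given the past, the increment of $v^{\mathsf T}G_i(s)v$ has $L^q$ norm at most $n^{C\epsilon}\mathsf v_i/(n\tau_i)$. Its conditional mean is at most $n^{C\epsilon}\mathsf v_i/(n\tau_i)^{3/2}$.

Cauchy's formula gives the same bounds for $\mathsf v_i$, with an extra factor $C/(\kappa\tau_i)$. Stop when $\mathsf v_i>2\mathsf v_j$, and apply Burkholder's and Markov's inequalities. ∎

Choose $k_\star$ with $\tau_\star:=\tau_{k_\star}\sim n^{-\epsilon_3}$, and put $\varsigma=1/(b\tau_\star)$. Define
$$G_\star=(\Lambda-\tau_\star R(M)-H_{k_\star})^{-1}$$
when this matrix is positive definite with norm at most $\tau_\star^{-3}$, and put $G_\star=0$ otherwise. Let $\mathsf p$ denote any quantity that is $O(n^{C\epsilon_3})$.

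By (B.2)–(B.4), it is likely that $G_\star^{-1}-G_{k_\star}(0)^{-1}=O(\mathsf pn^{-1/2})$. Lemma C.2 with $j=0$ then shows that, for each deterministic bounded $v$, it is likely that
$$v^{\mathsf T}(G_\star-M)v=O(\mathsf pn^{-1/2}),\qquad|G_\star v|^2\le C\varsigma.\tag{C.2}$$

**Lemma C.3.** *Let $v,v'$ be deterministic bounded vectors, and let $B$ be a deterministic bounded symmetric matrix.*

1. *It is likely that $v^{\mathsf T}G_\star BG_\star v=\varsigma\langle B\rangle\,v^{\mathsf T}Wv+O(1)$.*
2. *The variable $F=\sqrt n\,v^{\mathsf T}G_\star v'$ satisfies $\mathbb E(F-\mathbb EF)^4=3(\operatorname{Var}F)^2+O(\mathsf pn^{-1/2})$.*

*Proof.* (1) Replace $A$ by $A+\alpha B$, with $\alpha=\tau_\star^4$. By Lemma 2.4, $M$ changes by $O(\alpha)$. Also $G_\star^{-1}$ changes by $-\alpha(B-\langle B\rangle I)+O(\alpha\tau_\star)$. Apply (C.2) to both models and expand the inverse. This gives
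$$v^{\mathsf T}G_\star(B-\langle B\rangle I)G_\star v=O(1).$$
By (B.3), (B.5) and Lemma C.2,
$$\tau_\star\,v^{\mathsf T}G_\star\mathcal S(W)G_\star v=v^{\mathsf T}Wv+O(\mathsf pn^{-1/2}).$$
Since $\langle\mathcal S(W)\rangle=b$, these two estimates give $|G_\star v|^2=\varsigma\,v^{\mathsf T}Wv+O(1)$. The claim follows.

(2) Superscripts indicate removed samples. Estimate (C.2) also holds with one or two samples removed. So, off a negligible event, the Sherman–Morrison formula applies, with coefficient $\chi_iw_i+O(\mathsf pn^{-1/2})$. All errors below are in $L^8$.

Put $\mathbf a=G_\star^{(i)}v$ and $\mathbf a'=G_\star^{(i)}v'$. Then
$$D_i:=F-F^{(i)}=\sqrt n\,\chi_iw_i\langle\mathbf a,y_i\rangle\langle\mathbf a',y_i\rangle+O(\mathsf p/n)=O(\mathsf pn^{-1/2}).$$
The martingale differences of $F$ are $D_i'=(\mathbb E_i-\mathbb E_{i-1})D_i$, so $F-\mathbb EF=O(\mathsf p)$. Let $\psi(t)$ be $t-\mathbb EF$ or $(t-\mathbb EF)^3$. Since $\mathbb E[D_i'\psi(F^{(i)})]=0$, Taylor's formula gives
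$$\mathbb E[(F-\mathbb EF)\psi(F)]=\sum_i\mathbb E[D_i'D_i\,\psi'(F^{(i)})]+O(\mathsf pn^{-1/2}).$$

Let $\tilde{\mathbf a},\tilde{\mathbf a}'$ be obtained by resampling the samples after the $i$th. Integrate $nD_i'D_i$ over the $i$th sample. Up to $O(\mathsf pn^{-1/2})$, the result is the average over the resampling of
$$\Gamma_i=\operatorname{Cov}_x\big(\chi w\langle\mathbf a,x\rangle\langle\mathbf a',x\rangle,\ \chi w\langle\tilde{\mathbf a},x\rangle\langle\tilde{\mathbf a}',x\rangle\big).$$
This is a bounded four-linear form in $\mathbf a,\mathbf a',\tilde{\mathbf a},\tilde{\mathbf a}'$.

Removing another sample $y_l$ changes each affected argument by a bounded multiple of a vector like $\langle\mathbf a^{(l)},y_l\rangle G_\star^{(il)}y_l$. That vector has norm $O(\mathsf pn^{-1/2})$. So terms in which two or more arguments change are $O(\mathsf p/n)$. A term in which one argument changes is a bounded multiple of a product of two linear forms in $y_l$. Their coefficient vectors are independent of $y_l$, so this term is also $O(\mathsf p/n)$.

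By the Efron–Stein inequality, $\operatorname{Var}\Gamma_i\le\mathsf p/n$. Consequently
$$\mathbb E[(F-\mathbb EF)\psi(F)]=\bar\Gamma\,\mathbb E\psi'(F)+O(\mathsf pn^{-1/2}),\qquad\bar\Gamma=\frac1n\sum_i\mathbb E\Gamma_i.$$
The two choices of $\psi$ prove the claim. ∎

*Proof of Proposition C.1.* Each discrepancy has the form $\mathcal K(u_1,\dots,u_\nu)$, where $\mathcal K$ is a deterministic tensor of order $\nu\in\{2,4\}$. Let $\|\mathcal K\|_\star$ be the Hilbert–Schmidt norm of $(G_\star^{1/2})^{\otimes\nu}\mathcal K$.

For $\nu=2$, the tensor is $B-\langle B\rangle I$, with $B=R(M)$ or $B=\mathcal S(W)$. Sum Lemma C.3(1), applied to $\mathcal K$, over an eigenbasis of $\mathcal K$. This gives $\mathbb E\|\mathcal K\|_\star^2\le Cn$.

For $\nu=4$, let $x,x'$ be independent test samples. Then
$$\|\mathcal K\|_\star^2=\mathbb E_{x,x'}\big[w^2w'^2(x^{\mathsf T}G_\star x')^4\big]-6b\,\mathbb E_x\big[w^2(x^{\mathsf T}G_\star^2x)^2\big]+3b^2(\operatorname{tr}G_\star^2)^2+6b^2\operatorname{tr}G_\star^4.\tag{C.3}$$
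By Lemma C.3(1), the last three terms have total expectation $-3n^2b^2\varsigma^2+O(n^2\varsigma)$.

For the first term, put $F=\sqrt n\,y^{\mathsf T}G_\star y'$. Fix $x$, and apply Lemma C.3(1) with $v=y$ and $B=\mathbb E[f\,xx^{\mathsf T}]$, where $\|f\|_{L^2}\le1$. By duality,
$$\mathbb E[F^2\mid x,x']=\varsigma\,(y^{\mathsf T}Wy)(y'^{\mathsf T}Wy')+O(1)\qquad\text{in }L^2(x').$$
Also $\|\mathbb EG_\star\|\le C$ by (C.2), so $\mathbb E[F\mid x,x']$ is bounded in $L^4$. By Lemma C.3(2), the first term of (C.3) has expectation at most $n^2(3b^2\varsigma^2+C\varsigma^{3/2})$. The leading terms cancel, and
$$\mathbb E\|\mathcal K\|_\star^2\le Cn^2\varsigma^{3/2}.$$

Now choose $u_1,\dots,u_\nu$ to maximize the absolute discrepancy, with signs making it nonnegative. Set them to zero off the likely events above. Let $u_1',\dots,u_\nu'$ be a conditionally independent copy, given the first $k_\star$ samples. The Cauchy–Schwarz inequality, applied to $\mathcal K$ and $\mathbb E_{k_\star}[u_1\otimes\cdots\otimes u_\nu]$, gives
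$$\mathbb E\,\mathcal K(u_1,\dots,u_\nu)\le\big(\mathbb E\|\mathcal K\|_\star^2\big)^{1/2}\Big(\mathbb E\prod_{l}u_l^{\mathsf T}G_\star^{-1}u_l'\Big)^{1/2}.$$

Apply Lemma C.2 with $j=k_\star$ and $v=G_\star^{-1}u_l'$. It is likely that
$$\langle u_l,v\rangle^2\le\eta_w^2|Gv|^2\le\frac{C\eta_w^2}\tau\,\mathsf v_{k_\star}\le\frac{C\eta_w^2\tau_\star}\tau\,|G_\star v|^2\le Cn^{-1+2\epsilon_2}\tau_\star.$$
The complementary event is negligible, since $\|G_\star^{-1}\|\le Cn$. The expected maximal discrepancy is therefore $O(n^{2\epsilon_2}\tau_\star^{1/4})$. Markov's inequality completes the proof. ∎

## Appendix D. Proof of the Tracy–Widom limit

In the two martingale arguments below, we stop when the tested bound fails or when the new sample violates one of the likely bounds. As in Appendix B, this has a negligible effect on conditional means.

### D.1 The eigenvalue density near the edge

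**Lemma D.1.** *Let $\eta_*=n^{-2/3+\epsilon_1}$. It is likely that*
$$\frac1n\big|\operatorname{Im}\operatorname{tr}(\lambda_1+E+i\eta-H)^{-1}\big|\asymp\sqrt{|E|+\eta}$$
*for all $-n^{-1/2}\le E\le0$ and $\eta_*+\sqrt{\eta_*|E|}\le\eta\le n^{-1/2}$.*

*Proof.* It suffices to treat a fine grid of $(E,\eta)$. Let $s=-\sqrt{(E+i\eta)/a}$. Then $-\operatorname{Im}s\asymp|s|$ and $n\eta^2/|s|\ge cn^{3\epsilon_1/2}$. Also $n\eta|s|\ge cn^{3\epsilon_1/2}$.

Choose $j$ with $\tau_j\sim n^{3\epsilon}|s|$, and put $B_j=G_j(s)$. Proposition B.1 and the proof of Theorem 3.1(1) give
$$z_j(s)=\lambda_1+E+i\eta+o(\eta),\qquad[B_j-M-sW]=o(|s|).$$
The same estimates show that $\operatorname{Im}z_j(s)=\eta(1+o(1))$ on a likely event determined by the first $j$ samples.

Continue the flow without solving (B.2). Set $U_j=z_j(s)I-\tau_j\mathcal R(B_j)$, and for $i\ge j$ let
$$B_i=(U_i-H_i)^{-1},\qquad U_{i+1}=U_i+\mathcal R(B_i)/n.$$
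With $\tilde\tau_i=\tau_i+\eta/|s|$, we test the bound
$$[B_i-B_j]+n^{-1}|\operatorname{tr}(B_i-B_j)|\le n^{\epsilon_1/10}(n\tilde\tau_i)^{-1/2}.\tag{D.1}$$
Its right side is $o(|s|)$. While it holds,
$$U_i=z_j(s)I-\tau_i\mathcal R(B_j)+O\big(n^{\epsilon_1/5}\sqrt{|s|/n}\big),$$
and this error is $o(\eta)$. Hence $\operatorname{Im}U_i\asymp|s|\tilde\tau_iI$.

The identity $B_i^*(\operatorname{Im}U_i)B_i=-\operatorname{Im}B_i$ now gives $\|B_i\|_F^2\le Cn/\tilde\tau_i$. By Lemma A.2, the next increment of $B_i$ is at most $n^{C\epsilon}/(n\tilde\tau_i)$ in $\|\cdot\|_*$. Its conditional mean is at most $n^{C\epsilon}(n\tilde\tau_i)^{-3/2}$. Burkholder's inequality proves (D.1) up to $i=n$.

At the last step, $U_n=(\lambda_1+E+i\eta)I+o(\eta)$ and $\operatorname{Im}\operatorname{tr}B_n=n(1+o(1))\operatorname{Im}s$. Removing the error $o(\eta)$ from $U_n$ changes the trace by $o(\eta)\|B_n\|_F^2=o(n|s|)$. ∎

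We apply this to $\tilde H=H_k+\tau R(M)$, which is a model of the form (1.1) with sample size $k$. The triple $(\Lambda,M,\frac knW)$ solves its edge equations up to $O(\tau)$. By Lemma 2.4 it is regular, with constant $a+O(\tau)$. By (B.2) and (B.3),
$$\|V-\tilde H+z_k(0)I\|\le C\tau[G-M]\le n^{C\epsilon}\sqrt{\tau/n}=o(\eta_*).$$
Thus Lemma D.1 holds for $V$, with $2\eta_*$ in place of $\eta_*$. Also (B.9) holds for $V$ when $\eta\asymp\tau^2$.

### D.2 Replacement of the last samples

Condition on the first $k$ samples, on an event of probability $1-o(1)$ where all the preceding conclusions hold. By (B.2),
$$H-\big(z_k(0)+L_n-L_k\big)I=V+\sum_{i>k}(\chi_iy_iy_i^{\mathsf T}-Y_i),\qquad Y_i=\frac{\mathcal R(G)+(h_i-\mathbb Eh)I}n.\tag{D.2}$$
We compare two kinds of summands $\chi yy^{\mathsf T}-Y$, each with a weight $\omega$.

- The *original* kind is as in (D.2), with $\omega=f_G$.
- The *Gaussian* kind has $\chi=1$ and $y\sim\mathcal N(0,\sqrt b\,P/n)$, with $\omega=\sum_{j=0}^r(y^{\mathsf T}Gy)^j$ and $Y=\mathbb E[\omega yy^{\mathsf T}]$.

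Both kinds satisfy (A.1), $\|Y\|\le C/n$ and $\mathbb E(\omega yy^{\mathsf T}-Y)=0$. For both, it is likely that $\omega$ is bounded and equals $\chi/(1-\chi y^{\mathsf T}Gy)+O(n^{-4})$.

Let $[\![B]\!]$ be the sum of $|\operatorname{tr}B|/n$ and the two norms $\|y^{\mathsf T}By\|_{L^q}$. Then $[\![B]\!]\le C\|B\|_*$.

**Lemma D.2.** *Let $\mathsf H$ be $V$ plus at most $n\tau$ independent summands of either kind. Let $|z|\le n^{-2/3+2\epsilon_1}$ and $\operatorname{Im}z\ge n^{-2/3-C_1\epsilon_1}$. Put $\mathsf G=(z-\mathsf H)^{-1}$ and $\mathsf F=\mathsf G-G$. With $C$ depending only on $C_1$, it is likely that*
$$\|\mathsf G\|_F\le n^{2/3+C\epsilon_1},\qquad[\![\mathsf F]\!]\le n^{-1/3+C\epsilon_1}.$$
*For $\mathsf G-P\mathsf GP$ and $\mathsf F-P\mathsf FP$, these bounds improve by a factor $n^{-\epsilon_2/4}$.*

*Proof.* Let $\eta_0=n^{-2/3+6\epsilon_1}$, and let $B_j$ be the resolvent at $i\eta_0$ after $j$ summands. Put $\mathsf f_I=\eta_0^{-1/4}$ and $\mathsf f_{P^\perp}=\eta_w^{-1/4}$. For $Q,Q'\in\{I,P^\perp\}$, we test
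$$[\![Q(B_j-B_0)Q']\!]\le\eta_0\,\mathsf f_Q\mathsf f_{Q'}.\tag{D.3}$$
While this holds, (C.1) and the identity $\eta_0\|QB_j\|_F^2=|\operatorname{Im}\operatorname{tr}QB_jQ|$ give $\|QB_j\|_F^2\le Cn\mathsf f_Q^2$. Since $B_0-G=-i\eta_0B_0G$, we also have $[\![B_j-G]\!]\le C\eta_0^{3/4}\tau^{-1/2}$. Up to a factor $n^\epsilon$, this bounds the difference between $\chi/(1-\chi y^{\mathsf T}B_jy)$ and $\omega$.

Lemma A.2 and Burkholder's inequality now bound the left side of (D.3) by
$$n^{C\epsilon}\,\mathsf f_Q\mathsf f_{Q'}\Big(\sqrt{\tau/n}+\eta_0^{3/4}\tau^{1/2}+\tau n^{-1/2}\eta_0^{-1/4}\Big)=o(\eta_0\mathsf f_Q\mathsf f_{Q'}).$$
The three terms come from the martingale, the change of weight and the remainder. This proves (D.3).

To pass from $i\eta_0$ to $z$, use the resolvent identity and the bound $\|(i\eta_0-\mathsf H)(z-\mathsf H)^{-1}\|\le n^{C\epsilon_1}$. It gives
$$\|Q\mathsf G\|_F\le n^{1/2+C\epsilon_1}\mathsf f_Q,\qquad[\![Q\mathsf FQ']\!]\le n^{-2/3+C\epsilon_1}\mathsf f_Q\mathsf f_{Q'}.$$
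These imply the assertions. ∎

We smooth the eigenvalue count with
$$\psi(u)=\frac1\pi\big(2\operatorname{arccot}u-\operatorname{arccot}(u/2)\big).$$
This function decreases from $1$ to $0$, and $|\psi(u)-\mathbf 1_{u<0}|\le C/u^2$. For $E=O(n^{-2/3})$, let
$$\mathcal X_E(\mathsf H)=\operatorname{tr}\psi\big((E-\mathsf H)/\eta\big),\qquad\eta=n^{-2/3-C_1\epsilon_1},\qquad l=n^{-2/3-\epsilon_1}.$$
Then $\mathcal X_E$ lies between the numbers of eigenvalues above $E+l$ and above $E-l$, up to an error $C\eta^2\|\mathsf G(E+il)\|_F^2$. By Lemma D.2, this error is $o(1)$ if $C_1$ is a large constant. So it suffices to compare $\mathbb E\Phi(\mathcal X_{E_1},\dots,\mathcal X_{E_m})$ for bounded smooth $\Phi$ with bounded derivatives.

Swap the summands one at a time, and let $\mathsf H$ omit the current one. The statistic $\mathcal X_E$ is a fixed linear combination of $\operatorname{Im}\operatorname{tr}\log(z-\mathsf H)$ at $z=E+i\eta$ and $z=E+2i\eta$. Adding the summand changes this trace by
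$$\log\det(I+\mathsf GY)+\log\big(1-\chi y^{\mathsf T}(\mathsf G^{-1}+Y)^{-1}y\big).$$
By Lemma D.2, it is likely that this equals a real number plus $\Delta_1+\Delta_2+O(n^{-1+C\epsilon_1})$, where
$$\Delta_1=\operatorname{tr}\mathsf FY-\omega\,y^{\mathsf T}\mathsf Fy,\qquad\Delta_2=-\tfrac12\operatorname{tr}(\mathsf GY)^2+\omega\,y^{\mathsf T}\mathsf GY\mathsf Gy-\tfrac12\omega^2(y^{\mathsf T}\mathsf Fy)^2.$$
Here $\Delta_1=O(n^{-1/3+C\epsilon_1})$ has conditional mean zero, and $\Delta_2=O(n^{-2/3+C\epsilon_1})$.

Expand $\Phi$ to second order. Only the means of $\Delta_2$ and of products $\operatorname{Im}\Delta_1(z)\operatorname{Im}\Delta_1(z')$ remain. Replacing $\mathsf G,\mathsf F$ by $P\mathsf GP,P\mathsf FP$ costs $n^{-2/3-\epsilon_2/4+C\epsilon_1}$. After that replacement, the means depend on the summand only through the joint second moments of the entries of $\omega Pyy^{\mathsf T}P$ and $PYP$.

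Work in the eigenbasis of Proposition C.1. For the original kind, we have $\omega=\chi w+O(n^{-1/4})$ in $L^4$, and $nPYP=hP+O(n^{-\epsilon_3/5})$ entrywise. Also $\mathbb E[\chi wh\,xx^{\mathsf T}]=\mathcal S(W)$. Therefore, up to $O(n^{-\epsilon_3/5})$,
$$n^2\,\mathbb E[\omega^2y_\alpha y_\beta y_\gamma y_\mu]=b(\delta_{\alpha\beta}\delta_{\gamma\mu}+\delta_{\alpha\gamma}\delta_{\beta\mu}+\delta_{\alpha\mu}\delta_{\beta\gamma}),$$
$$n^2\,\mathbb E[\omega y_\alpha y_\beta Y_{\gamma\mu}]=n^2\,\mathbb E[Y_{\alpha\beta}Y_{\gamma\mu}]=b\,\delta_{\alpha\beta}\delta_{\gamma\mu}.$$
The Gaussian kind satisfies the same identities.

There are $O(n^{6\epsilon_2})$ index combinations and $n\tau$ swaps. The total error is at most
$$n^{C\epsilon_1}\big(n^{-1/3}+n^{-\epsilon_2/4}+n^{6\epsilon_2-\epsilon_3/5}\big)=o(1).$$
So we may take every summand in (D.2) to be Gaussian.

### D.3 The Gaussian model

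Let $N=\operatorname{rank}P$ and $t=b\tau$. Let $V_P$ be the restriction of $V$ to the range of $P$. The Gaussian summands act only on this range.

We use the following result of [5]. A Wishart matrix of dimension $N$ with $n'$ degrees of freedom, centred and divided by $\sqrt{n'}$, is within $o(1)$ in total variation of a GOE matrix with unit off-diagonal variance, provided $N^3/n'\to0$. Here $n'=n\tau$.

Wick's formula gives
$$n\tau\,Y=\tau\sqrt b\,P+\frac tn\big(\operatorname{tr}(PG)\,P+2PG\big)+O(n^{-1+C\epsilon_2}).$$
Moreover $t\|G\|/n=o(n^{-2/3})$. Up to an error $o(n^{-2/3})$, the Gaussian model on the range of $P$ is therefore
$$V_P+\mathcal W-\frac tn\operatorname{tr}(PG)\,I,\tag{D.4}$$
where $\mathcal W$ is a GOE matrix with off-diagonal variance $t/n$. The remaining eigenvalues lie below $-\eta_w$.

We state the theorem of Landon and Yau at the right edge.

**Theorem D.3** ([19, Definition 2.1 and Theorem 2.2]). *Let $V'$ be a deterministic diagonal $N\times N$ matrix, with bounded norm and largest entry $0$. Let $m'(z)=N^{-1}\operatorname{tr}(V'-z)^{-1}$, and let $\eta_*'=N^{-\phi_*}$ with $0<\phi_*\le2/3$. Suppose that*

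- *$\operatorname{Im}m'(E+i\eta)\asymp\sqrt{|E|+\eta}$ for $-1\le E\le0$ and $\eta_*'+\sqrt{\eta_*'|E|}\le\eta\le10$;*
- *$\operatorname{Im}m'(E+i\eta)\asymp\eta/\sqrt{E+\eta}$ for $0\le E\le1$ and $\eta_*'\le\eta\le10$.*

*Let $N^c\eta_*'\le t'^2\le N^{-c}$, and let $\mathcal W'$ be GOE with off-diagonal variance $t'/N$. Let $\zeta'>0$ minimize $\zeta-t'm'(\zeta)$, with minimum $E'$. Put $a'=t'^3N^{-1}\operatorname{tr}(\zeta'-V')^{-3}$. Then*
$$\big(a'^{-1/3}N^{2/3}(\lambda_j(V'+\mathcal W')-E')\big)_{j\le m}\Longrightarrow(\mathsf T_j)_{j\le m}.$$

Let $v_1=\lambda_1(V)$. Take $V'=C_0(V_P-v_1)/\eta_w$, with $C_0$ a large constant. By (C.1), eigenvalues outside the window contribute at most $C\eta\,\eta_w^{-1/2}$ to the quantity in Lemma D.1. For $\eta\le11\eta_w/C_0$, this is a small fraction of that quantity. So $N\asymp n\eta_w^{3/2}$, and the first hypothesis holds with $\eta_*'\asymp n^{\epsilon_1-\epsilon_2}$.

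The second hypothesis follows from the first. Indeed, for $E\ge0$,
$$\operatorname{Im}m'(E+i\eta)\asymp\frac\eta{E+\eta}\operatorname{Im}m'\big(i(E+\eta)\big).$$
The rescaled variance is $t'\asymp n^{\epsilon_1-\epsilon_2/2}$, which is admissible.

Undo the scaling. Let $\zeta_*>v_1$ minimize
$$\Xi(\zeta)=\zeta+\frac tn\operatorname{tr}(\zeta-V_P)^{-1}.$$
The leading eigenvalues of (D.4) have the GOE limit, with centre $\Xi(\zeta_*)-\Xi(0)$ and scale $a_V^{1/3}n^{-2/3}$, where
$$a_V=\frac{t^3}n\operatorname{tr}(\zeta_*-V_P)^{-3}.$$
It remains to identify these two constants.

By (B.9) for $V$ and by (C.1), for $\zeta-v_1\asymp\tau^2$ we have
$$\frac1n\operatorname{tr}(\zeta-V_P)^{-2}=\frac{1+o(1)}{2\sqrt{a(\zeta-v_1)}}.$$
The left side is convex in $\zeta$, so this asymptotic formula may be differentiated. It gives $\zeta_*-v_1\sim t^2/(4a)$ and $a_V\sim a$. It also gives $\Xi''\asymp\tau^{-2}$ in this range.

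Next, (B.3) and (B.5) give $n=\operatorname{tr}G^2J$, with $J=\tau\mathcal S(W)+O(\tau\Theta_k(0))$. By Proposition C.1 and (C.1),
$$|\Xi'(0)|=\Big|1-\frac tn\operatorname{tr}PG^2\Big|\le C\Big(\frac{n^{5\epsilon}}{\sqrt{n\tau^3}}+n^{-\epsilon_3/5}+\tau\eta_w^{-1/2}\Big).$$
Hence $|\Xi(\zeta_*)-\Xi(0)|\le C\tau^2\,\Xi'(0)^2=o(n^{-2/3})$.

*Proof of Theorem 3.1(2).* By (B.4), $z_k(0)=\Lambda+L_k+o(n^{-2/3})$. In view of (D.2), we have proved the asserted convergence conditionally on the first $k$ samples, on an event of probability $1-o(1)$. The limit does not depend on those samples. Since $\operatorname{Var}(L_n-L_k)=\tau\operatorname{Var}L_n$, asymptotic independence follows. ∎

## Appendix E. Proofs of the remaining results

*Proof of Corollary 3.2.* Pass to a subsequence on which $a$ converges and $n^{1/3}\vartheta$ converges in $[0,\infty]$. If the second limit is zero, then $L_n=o_{\mathbb P}(n^{-2/3})$. Otherwise $n\vartheta\to\infty$, and $\sqrt{n/\vartheta}\,L_n$ is asymptotically standard Gaussian because $h$ is bounded. Apply Theorem 3.1(2). Each limit law is continuous, so the convergence of distribution functions is uniform. ∎

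*Proof of Corollary 4.1.* The $\mathsf T_j$ are almost surely distinct, so the first assertion follows from Theorem 3.1(2).

Write $\lambda_j'=\lambda_j(H')$. Interlacing gives $\lambda_{m+2}\le\lambda_{m+2}'\le\lambda_{m+1}'\le\lambda_1$. Hence $\lambda_{m+1}'-\lambda_{m+2}'=O_{\mathbb P}(n^{-2/3})$. The second assertion follows from
$$\lambda_1'-\lambda_1\le\lambda_1'-\lambda_{m+1}'\le m\max(1,\mathbb T(H'))^m\,(\lambda_{m+1}'-\lambda_{m+2}').\qquad∎$$

*Proof of Theorem 4.2.* The assertion about $\hat a$ is (B.9).

It is likely that $\lambda_1+\eta=z_n(s)$ for some $s$ with $-s\asymp n^{-1/5}$. At such $s$, and at steps $n-1$ and $n$, we have $\ell\asymp d\asymp n^{-1/5}$ and $\Theta\le Cn^{-1/5+4\epsilon}$.

By exchangeability, consider $i=n$ and drop the index. Put $G^\circ=(z_n(s)-H_{n-1})^{-1}$. The Sherman–Morrison formula gives
$$\hat h_n=\frac{\chi\,|\dot z_n|\,|G^\circ y|^2}{1-\chi y^{\mathsf T}G^\circ y}.$$
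By Step 2 of Appendix B, $(G^\circ)^{-1}-G_{n-1}^{-1}=O(n^{\epsilon-1})$ and $\dot z_n-\dot z_{n-1}=O(n^{\epsilon-1}/d)$. At step $n-1$, (B.5) reads $J=|\dot z_{n-1}|I+O(1/n)$. Therefore
$$\hat h_n=\frac{\chi\,y^{\mathsf T}\dot G_{n-1}(s)y}{1-\chi\,y^{\mathsf T}G_{n-1}(s)y}+O(n^{-1/2}).$$
By (A.4), (B.3) and Markov's inequality, it is likely that the quotient equals $h_n+O(n^{-1/5+5\epsilon})$ at all grid points $s$ of this size. Cauchy's formula extends the bound between grid points. This proves the first assertion.

By Bernstein's inequality, the empirical standard deviation of the $h_i$ is $\vartheta^{1/2}+O_\prec(n^{-1/2})$. Hence
$$\sqrt{\hat\vartheta/n}-\sqrt{\vartheta/n}=O_\prec(n^{-7/10})=o_{\mathbb P}(n^{-2/3}).$$
The last assertion now follows from Corollary 3.2. ∎
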